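\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
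\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\rb}{\overline{\rho}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Ihara's lemma at $p$ for definite unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ihara's lemma for mod $p$ automorphic forms on a definite unitary group of rank $n$ at a split place above $p$, in the following form: after localization at a generic maximal ideal, no irreducible subrepresentation involves a generalized Steinberg representation other than the Steinberg representation. We obtain this for $n=3$ and every $p$. When $p\geq 2n$, the $p$-adic places are split and the given place is unramified over $p$, we obtain it for $n\leq 5$, and for the constituents of unramified principal series in every rank. No condition is imposed on the local Galois representation at $p$. The proof restricts automorphic forms to a unitary group of rank $n-1$ and deforms the restriction by means of a tame norm relation.
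\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ihara's lemma \cite{Iha75} underlies most constructions of congruences between modular forms of different levels. For a definite quaternion algebra, it says that the non-Eisenstein mod $p$ automorphic forms contain no one-dimensional representation of the local group at a split place $v$. The proof, by strong approximation, is valid whether or not $v$ divides $p$. When it does, the lemma produces congruences between different weights, and serves as a substitute for the Hasse invariant \cite{EK03}. For definite unitary groups of higher rank and $v\nmid p$, Clozel, Harris and Taylor \cite[Conjecture~B]{CHT08} conjectured that every irreducible non-Eisenstein subrepresentation has a Whittaker model. Cases of this have been proved by Boyer \cite{Boy1,Boy2} and Yang \cite{Yan}.

This article treats the case $v\mid p$ in rank $n\geq 3$. Let $G$ be the unitary group of a totally definite hermitian space for a CM extension $E/F$, with $G(F_v)\simeq\GL_n(F_v)$. Let $\cS(K^v)_\fm$ be the space of mod $p$ automorphic forms of level $K^v$ away from $v$, localized at a maximal ideal $\fm$ of the Hecke algebra. As in \cite{Yan}, we replace the non-Eisenstein condition by a genericity condition on $\fm$; ours concerns a single auxiliary place (Definition \ref{de:generic}). Whittaker models do not exist in characteristic $p$, but Herzig's classification \cite{Her11} provides a substitute. Every irreducible admissible representation is induced from supersingular representations and twists of generalized Steinberg representations $\Sp_Q$. We call it \emph{degenerate} if some $Q$ is not a Borel subgroup. For $n=2$, the degenerate representations are exactly the characters. By \emph{Ihara's lemma at $p$} we mean the assertion that $\cS(K^v)_\fm$ has no degenerate irreducible subrepresentation (Conjecture \ref{co:ihara}).

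The assertion is of interest when the local Galois representation at $v$ is special, for instance when it has two characters with cyclotomic ratio. Such representations are excluded in most work on mod $p$ local-global compatibility. The closest earlier result known to us is that of Breuil and Ding \cite{BrD20}. For $F_v=\Q_p$, and under assumptions on the local residual representation, they describe the ordinary parts of completed cohomology along parabolic subgroups with blocks of size at most two, using the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$. We know of no result for $n\geq 3$ without local assumptions.

We show in Theorem \ref{th:end} that, for every $p$ and every $F_v$, there is no nonzero map
\[
(\eta\circ\det\nolimits_j)\times\tau\to\cS(K^v)_\fm\qquad\text{or}\qquad\tau\times(\eta\circ\det\nolimits_j)\to\cS(K^v)_\fm,
\]
where $j\geq 2$, $\eta$ is a character, and $\tau$ is any smooth representation of $\GL_{n-j}(F_v)$. This proves Ihara's lemma at $p$ for $n=3$. Now suppose that $p\geq 2n$, that the $p$-adic places of $F$ split in $E$, and that $F_v/\Q_p$ is unramified. In Theorem \ref{th:middle} we treat characters in the other positions. As a result, Ihara's lemma at $p$ holds for $n\leq 5$, and for all constituents of unramified principal series in every rank (Corollary \ref{co:main}). In these cases, every nonzero map from a principal series to $\cS(K^v)_\fm$ has irreducible image. We do not prove the conjecture in full; Remark \ref{re:left} lists what remains.

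Both theorems come from statements about the subgroup $H\subseteq G$ of rank $n-1$. We prove that an element of the group algebra of $H(F_v)$ that is homogeneous of nonzero degree has no nonzero eigenvalue on $\cS(K^v)_\fm$ (Theorem \ref{th:twist}), and that the spherical Hecke algebra of $H(F_v)$ acts without torsion (Theorem \ref{th:free}). A degenerate subrepresentation would contain a form violating one of these. We restrict that form to $H$. A tame norm relation then shows that the restriction deforms freely at auxiliary places, and that the deformations still satisfy the same equation at $v$. This is impossible, because Hecke eigenvalues at $v$ move in such families.

Tame norm relations for the pair $(G,H)$ in the direction of the determinant are due to Lai and Skinner \cite{LS}. We need one for the whole group $H(O_w)$, and prove it with the Brauer homomorphism of Treumann and Venkatesh \cite{TV16}. The group ring valued forms of Section \ref{ss:twist} are tame versions of the theta elements of \cite{BD96,Liu}. The use of tame characters of $p$-power order to propagate nonvanishing appears in the work of Kriz and Nordentoft \cite{KN}. Section \ref{ss:tw} is a version at finite level of the dimension count of Taylor--Wiles and Kisin \cite{TW95,Kis09}.

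\subsection*{Notation and conventions}

\begin{itemize}
\item We fix a prime $p$, and put $k\coloneqq\overline\F_p$.
\item We fix a CM extension $E/F$ with $F\neq\Q$, and a $p$-adic place $v$ of $F$ that splits in $E$. For a finite place $w$ of $F$, the symbols $O_w,\fp_w,\varpi_w,q_w$ have their usual meanings.
\item A split place $w$ always comes with a place of $E$ above it, which we are free to choose. We denote the geometric Frobenius and the inertia group there by $\Frob_w$ and $I_w$.
\item We fix a totally positive definite hermitian space $V$ over $E$ of rank $n\geq 3$ and an orthogonal decomposition $V=W\oplus Ee$. Put $r\coloneqq n-1$, $G\coloneqq\mathrm{U}(V)$ and $H\coloneqq\mathrm{U}(W)$.
\item We write $\sigma_1\times\cdots\times\sigma_s$ for unnormalized smooth induction from a block upper triangular parabolic subgroup, and $\ind$ for compact induction.
\item For an open subgroup $K'$ of a compact group $K$, we put $\Tr_{K'}^K\coloneqq\sum_{g\in K/K'}g$, acting on $K'$-fixed vectors.
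\end{itemize}

\section{Automorphic forms modulo $p$}

Let $U$ be $G$ or $H$, of rank $a$. For a ring $R$, let $\cS_U(R)$ be the module of locally constant $R$-valued functions on $U(F)\backslash U(\A_F^\infty)$, with the action by right translation. Let $K=\prod_wK_w$ be an open compact subgroup. Let $\Sigma$ be a finite set of finite places containing those that divide $p$, those that ramify in $E$, and those at which $K_w$ is not hyperspecial. For a split place $w$, the spherical Hecke algebra is $\Z[T_{w,1},\dots,T_{w,a},T_{w,a}^{-1}]$, and the Hecke polynomial is
\begin{equation}\label{eq:hecke}
\sum_{i=0}^a(-1)^iq_w^{i(i-1)/2}T_{w,i}X^{a-i}.
\end{equation}
Let $\T_U^\Sigma$ be the tensor product of these algebras over the split places $w\notin\Sigma$.

To an irreducible constituent $\sigma$ of $\cS_U(\overline\Q_p)$ is attached a semisimple representation $\rho_\sigma\colon\Gal_E\to\GL_a(\overline\Q_p)$, conjugate self-dual up to a twist, with the following properties; see \cite[Corollaire~5.3]{Lab11}, \cite[Theorem~2.3]{Gue11} and \cite{Car14}.
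\begin{itemize}
\item[(G1)] At a split place $w\nmid p$, the restriction of $\rho_\sigma$ to the Weil group and the Langlands parameter of $\sigma_w\otimes|\det|^{(1-a)/2}$ have the same semisimplification.
\item[(G2)] Suppose that $\rho_\sigma$ is irreducible and that $w\mid p$ is split. Then $\rho_\sigma$ is potentially semistable at $w$ with Hodge--Tate weights $0,\dots,a-1$, and its Weil--Deligne representation is, up to Frobenius semisimplification, the parameter of $\sigma_w\otimes|\det|^{(1-a)/2}$.
\end{itemize}
Thus a maximal ideal $\fm$ of $\T_U^\Sigma\otimes k$ occurring in $\cS_U(k)^K$ has a semisimple Galois representation $\rb_\fm$, for which \eqref{eq:hecke} is the characteristic polynomial of $\Frob_w$.

\begin{definition}\label{de:generic}
We say that $\fm$ is \emph{generic} if there is a split place $u\notin\Sigma$ such that the eigenvalues $\alpha_i$ of $\rb_\fm(\Frob_u)$ satisfy $\alpha_i\neq q_u\alpha_j$ for all $i\neq j$. A \emph{generic eigenform} is a nonzero element of $\cS_G(k)^K$, for some $K$ and $\Sigma$, that is killed by a generic maximal ideal.
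\end{definition}

\begin{remark}\label{re:generic}
This is a weak form of the condition of Caraiani and Scholze \cite{CS17}.
\begin{enumerate}
\item By the Chebotarev density theorem, if one such $u$ exists, then there are such places of arbitrarily large residue characteristic. Hence the condition survives enlarging $\Sigma$ and twisting by a character.
\item It holds if $\zeta_p$ does not lie in the field cut out by $\ad\rb_\fm$. It also holds if $\rb_\fm(\Gal_{E(\zeta_p)})$ contains an element with distinct eigenvalues. It does not require $\rb_\fm$ to be irreducible.
\end{enumerate}
\end{remark}

For a standard parabolic subgroup $Q$ of $\GL_a(F_v)$ and a ring $R$, put
\[
\Sp_Q(R)\coloneqq\Ind_Q^{\GL_a}R\Big/\sum_{Q'\supsetneq Q}\Ind_{Q'}^{\GL_a}R .
\]
By \cite[Theorem~1.1]{Her11}, every irreducible admissible $k$-representation of $\GL_n(F_v)$ can be written uniquely as
\begin{equation}\label{eq:herzig}
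\pi=\sigma_1\times\cdots\times\sigma_s .
\end{equation}
Here each $\sigma_i$ is either a supersingular representation of some $\GL_a(F_v)$ with $a\geq 2$, or is of the form $\Sp_{Q_i}(k)\otimes(\eta_i\circ\det)$ for a character $\eta_i$; and $\eta_i\neq\eta_{i+1}$ whenever both are defined.

\begin{definition}
A factor $\sigma_i$ is \emph{degenerate} if it is of the second kind and $Q_i$ is not the Borel subgroup. We say that $\pi$ is \emph{degenerate} if it has a degenerate factor.
\end{definition}

For an open compact subgroup $K^v$ of $G(\A_F^{\infty,v})$, put $\cS(K^v)\coloneqq\cS_G(k)^{K^v}$. It is an admissible representation of $\GL_n(F_v)$.

\begin{conjecture}[Ihara's lemma at $p$]\label{co:ihara}
If $\fm$ is generic, then no irreducible subrepresentation of $\cS(K^v)_\fm$ is degenerate.
\end{conjecture}

The constant functions show that some condition on $\fm$ is needed.

\begin{remark}\label{re:eigen}
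Let $x\in k[G(F_v)]$ and let $J\subseteq G(F_v)$ be a subgroup. The $J$-fixed vectors in $\cS(K^v)_\fm$ that are killed by $x$ form a $\T_G^\Sigma$-module, which is a union of finite-dimensional ones. If it is nonzero and $\fm$ is generic, it therefore contains a generic eigenform.
\end{remark}

\section{Tame norm relation}

In this section, $w$ is a split place with $q_w\equiv 1\pmod p$, and we omit it from the notation. Thus $V=W\oplus Fe$ is a vector space over a local field, $G=\GL(V)$ and $H=\GL(W)$. Fix a lattice $L_0\subseteq W$ and put $\Lambda_0\coloneqq L_0\oplus Oe$. Put $K\coloneqq\GL(L_0)$, and let $K^+$ be the kernel of $K\to\GL(L_0/\varpi L_0)$.

Let $\cU$ be the $\F_p$-vector space with basis the set of lattices in $V$. We regard its elements as finitely supported functions, and put $\delta\coloneqq[\Lambda_0]$. Let $T_i$ be the $G$-endomorphism of $\cU$ that sends $[\Lambda]$ to the sum of the $[\Lambda']$ such that $\varpi\Lambda\subseteq\Lambda'\subseteq\Lambda$ and $\Lambda/\Lambda'$ has length $i$. On $\cU^K$ we also have the Hecke operators of $H$, namely
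\[
S_ix\coloneqq\sum_hhx,
\]
where $h\in H/K$ runs over the cosets such that $\varpi L_0\subseteq hL_0\subseteq L_0$ and $L_0/hL_0$ has length $i$. All these operators commute on $\cU^K$. Since $q=1$ in $\F_p$, the two Hecke polynomials are
\[
P(X)=\sum_{i=0}^n(-1)^iT_iX^{n-i},\qquad P'(X)=\sum_{i=0}^r(-1)^iS_iX^{r-i}.
\]
Denote their resultant by $\cE$.

\begin{lemma}\label{le:brauer}
The function $\cE\delta$ vanishes at every lattice that is fixed by an element $s\in K$ of order $p$.
\end{lemma}

\begin{proof}
The ring $O$ contains $1/p$ and the $p$-th roots of unity. Hence $V$ and $W$ are the direct sums of the eigenspaces $V_\zeta$ and $W_\zeta$ of $s$, and the lattices fixed by $s$ are the direct sums of lattices in these eigenspaces. Restriction of functions to such lattices defines a map
\[
\Br\colon\cU^K\to\bigotimes_\zeta\cU_\zeta^{K_\zeta},
\]
where $\cU_\zeta$ and $K_\zeta$ are defined as above for $W_\zeta\subseteq V_\zeta$. Let $P_\zeta$ and $P'_\zeta$ be the corresponding polynomials.

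Take $x\in\cU^K$ and a lattice $\Lambda$ fixed by $s$. The value $(T_ix)(\Lambda)$ is a sum of terms $x(\Lambda'')$ over a set of lattices that is permuted by $s$, and the terms are constant on orbits. Orbits of size $p$ contribute zero, so only the fixed $\Lambda''$ remain. Likewise, in $(S_ix)(\Lambda)=\sum_hx(h^{-1}\Lambda)$ the terms are unchanged under $h\mapsto sh$. Only the cosets with $hL_0$ fixed by $s$ remain, and these have representatives in $\prod_\zeta\GL(W_\zeta)$. It follows that $\Br$ intertwines $P$ with $\prod_\zeta P_\zeta$, and $P'$ with $\prod_\zeta P'_\zeta$.

Let $A$ be the commutative ring generated by the coefficients of all $P_\zeta$ and $P'_\zeta$, modulo the annihilator of $\Br(\delta)$. Choose $\zeta\neq1$ with $V_\zeta\neq0$. As $s$ fixes $e$, we have $V_\zeta=W_\zeta$. The two kinds of Hecke operators for this $\zeta$ then have the same effect on $\Br(\delta)$, so $P_\zeta=P'_\zeta$ in $A[X]$. Two monic polynomials with a common monic factor of positive degree have resultant zero. Thus $\Br(\cE\delta)=0$.
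\end{proof}

\begin{proposition}\label{pr:norm}
We have $\cE\delta\in\Tr_{K^+}^K\bigl(\cU^{K^+}\bigr)$.
\end{proposition}

\begin{proof}
The element $\cE\delta$ is a linear combination of orbit sums $\Tr_J^K[\Lambda]$, where $\Lambda$ lies in its support and $J\subseteq K$ is the stabilizer of $\Lambda$. The Sylow pro-$p$ subgroups of $K$ are finite, so by Lemma \ref{le:brauer} the pro-order of $J$ is prime to $p$. Put $J^+\coloneqq J\cap K^+$. Then
\[
\Tr_J^K[\Lambda]=[J:J^+]^{-1}\Tr_{K^+}^K\Tr_{J^+}^{K^+}[\Lambda].\qedhere
\]
\end{proof}

\section{Restriction to the smaller group}

We first translate a generic eigenform so that its restriction to $H$ is nonzero and has prescribed ramification at one place. Compare the use of the Burger--Sarnak principle in \cite{Pra07}.

\begin{lemma}\label{le:restrict}
Let $\varphi$ be a generic eigenform, with maximal ideal $\fm$, that is fixed by an open compact subgroup $K_v\subseteq H(F_v)$. There exist an element $\varphi'\in k[G(\A_F^{\infty,v})]\varphi$, an open compact subgroup $K=\prod_wK_w$ of $H(\A_F^\infty)$ fixing $\varphi'$, a finite set $\Sigma$, a maximal ideal $\fn$ of $\T_H^\Sigma\otimes k$, and a split place $u\in\Sigma$ of residue characteristic $\ell>\max\{p,n^2\}$, with the following properties.
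\begin{enumerate}
\item For $w\notin\Sigma$, the group $K_w$ is the stabilizer of a lattice $L_w$ such that $L_w\oplus O_{E_w}e$ is self-dual, and the stabilizer of the latter lattice fixes $\varphi'$. The form $\varphi'$ is killed by $\fm$.
\item The group $K_u$ is pro-$\ell$, and the component $y$ of $\varphi'|_H$ in $\cS_H(k)^K_\fn$ is nonzero.
\item The representation $\rb_\fm$ is unramified at $u$. The wild inertia group at $u$ contains an element $z$ such that $\rb_\fn(z)$ is a scalar different from $1$.
\item The representation $\rb_\fn|_{I_u}$ is irreducible. If $p\nmid r$, then the matrix algebra $M_r(k)$ is spanned by the subalgebras $k[\rb_\fn(g)]$, where $g\in I_u$ runs over the elements such that $\rb_\fn(g)$ has distinct eigenvalues.
\end{enumerate}
\end{lemma}

\begin{proof}
By Remark \ref{re:generic}, we may choose $u$ as in Definition \ref{de:generic} with $\ell>\max\{p,n^2\}$, such that $\varphi$ is spherical at $u$. Put $\Pi\coloneqq k[G(F_u)]\varphi$. We use the following facts about $k$-representations of $\GL_n(F_u)$ from \cite[Chapter~II and \S III.1]{Vig96}.
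\begin{itemize}
\item An irreducible representation with an Iwahori-fixed vector embeds in an unramified principal series.
\item A principal series in which no two inducing characters have ratio $|\cdot|$ is irreducible, and has a Whittaker functional.
\item The restriction to $\GL_r(F_u)$ of a representation with a Whittaker functional contains $\ind_{N_r}^{\GL_r}\psi$. Here $N_r$ is the upper triangular unipotent subgroup and $\psi$ is any nondegenerate character.
\end{itemize}
An irreducible quotient of $\Pi$ has a spherical vector with the Hecke eigenvalues of $\varphi$. It is therefore a full principal series, and $\Pi$ contains $\ind_{N_r}^{\GL_r}\psi$.

Let $I^+$ be the standard pro-$\ell$ Iwahori subgroup of $\GL_r(F_u)$. Take an additive character $\psi_0$ of $F_u$ that is trivial on $\fp_u$ but not on $O_u$, and a character $\theta$ of $F_u^\times$ of $\ell$-power order that is nontrivial on $1+\fp_u^2$. Define a character of $I^+$ by
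\[
\chi(g)\coloneqq\psi_0(g_{12}+\cdots+g_{r-1,r}+\varpi_u^{-1}g_{r1})\,\theta(\det g).
\]
It agrees with a nondegenerate character $\psi$ on $N_r\cap I^+$. Hence $\Pi$ contains a nonzero vector $\varphi_1$ on which $I^+$ acts by $\chi$. Since $G(F)$ is dense in $G(F_u)\times G(F_v)$, there is $g\in G(\A_F^{\infty,u,v})$ with $\varphi_1(g)\neq0$. Put $\varphi'\coloneqq g\varphi_1$, so that $\varphi'|_H\neq0$. Take $K_u=\ker\chi$, and choose the remaining $K_w$, the set $\Sigma$ and the ideal $\fn$ so that (1) and (2) hold.

As $I^+$ is pro-$\ell$, the $\chi$-isotypic part of $\cS_H(k)^K_\fn$ lifts to characteristic zero. So $\rb_\fn$ is the reduction of $\rho_\sigma$ for some $\sigma$ such that $\sigma_u$ contains the lift of $\chi$. Then $\sigma_u$ is the twist by $\theta$ of a simple supercuspidal representation \cite[\S9]{GR10}. Since $\ell\nmid r$, the parameter $\rho_0$ of the latter is induced from a character of conductor $\fp_L^2$ of a totally ramified extension $L/F_u$ of degree $r$ \cite{AL16}. Its only slope is $1/r$. Thus $\rho_0$ is trivial on the second ramification group in the upper numbering, while $\theta$ is not. This gives (3), by (G1).

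For (4), we may ignore the scalar $\theta$. Let $\tau\in I_u$ generate the cyclic group $I_u/I_L$ of order $r$, and let $\kappa$ be the residue field of $L(\mu_r)$. By local class field theory, wild inertia acts in $\rho_0$ through a quotient isomorphic to $\kappa$, on which $\tau$ acts as multiplication by a primitive $r$-th root of unity $\zeta$. It acts by the characters $x\mapsto\xi(\zeta^ix)$ for $0\leq i<r$, with $\xi$ nontrivial. These are distinct, also modulo $p$, and $\tau$ permutes them cyclically. Hence $\rb_\fn|_{I_u}$ is irreducible, the image of $\kappa$ spans the diagonal algebra $\mathfrak{D}$, and
\[
M_r(k)=\bigoplus_{j=0}^{r-1}\mathfrak{D}\,\rb_\fn(\tau)^j .
\]
The $\ell$-group $\kappa$ is not a union of $r(r-1)/2<\ell$ proper subgroups. So some element of $\kappa$ has distinct eigenvalues, and it generates $\mathfrak{D}$. For $x\in\kappa$, the element $x\tau$ has a characteristic polynomial of the form $X^r-c$, which is separable if $p\nmid r$. For $0<j<r$ we have $(x\tau)^j=x'\tau^j$, where $x'=(1+\zeta+\cdots+\zeta^{j-1})x$ ranges over all of $\kappa$. These elements span $\mathfrak{D}\,\rb_\fn(\tau)^j$, which proves (4).
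\end{proof}

Keep the data of Lemma \ref{le:restrict}.

\begin{definition}
A split place $w\notin\Sigma$ is \emph{admissible} if $q_w\equiv1\pmod p$, and $\rb_\fm(\Frob_w)$ and $\rb_\fn(\Frob_w)$ have no common eigenvalue. For a finite set $Q$ of admissible places, let $K(Q)\subseteq K$ be obtained by replacing $K_w$ with $K_w^+$ for $w\in Q$.
\end{definition}

At levels contained in $K$ and ramified at $Q$, localization at $\fn$ refers to $\T_H^{\Sigma\cup Q}$. At level $K$ this changes nothing, by the Chebotarev density theorem.

\begin{proposition}\label{pr:lift}
For every finite set $Q$ of admissible places, there is an element $y_Q\in\cS_H(k)^{K(Q)}_\fn$ such that $\Tr_{K(Q)}^Ky_Q\neq0$, and such that every element of $k[H(F_v)]$ that kills $\varphi$ also kills $y_Q$.
\end{proposition}

\begin{proof}
For $w\in Q$, let $\cE_w$ be the resultant of the characteristic polynomial of $\rb_\fm(\Frob_w)$ and the Hecke polynomial of $H(F_w)$. Consider the map from $\bigotimes_{w\in Q}\cU_w$ to $\cS_G(k)$ that sends $g\delta$ to $g\varphi'$. Under it, the operators $T_i$ become the Hecke eigenvalues of $\varphi'$. By Proposition \ref{pr:norm}, there is a $K(Q)$-fixed element $\varphi_Q\in\F_p[\prod_{w\in Q}G(F_w)]\varphi'$ with
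\[
\Tr_{K(Q)}^K\varphi_Q=\Bigl(\prod_{w\in Q}\cE_w\Bigr)\varphi'.
\]
Let $y_Q$ be the $\fn$-component of $\varphi_Q|_H$. Its trace is $(\prod_w\cE_w)y$. This is nonzero, since $\cE_w$ is invertible on $\cS_H(k)^K_\fn$ for admissible $w$. Finally, all the operations leading from $\varphi$ to $y_Q$ commute with $H(F_v)$.
\end{proof}

\section{Anticyclotomic twists}\label{ss:twist}

\begin{theorem}\label{th:twist}
Let $x\in k[H(F_v)]$ be a linear combination of elements that have the same determinant $d\in F_v^\times$, and suppose that $d$ is not a unit. Then $x\varphi\neq\varphi$ for every generic eigenform $\varphi$.
\end{theorem}

\begin{proof}
Suppose that $x\varphi=\varphi$. Apply Lemma \ref{le:restrict}, and put $b\coloneqq\dim\cS_H(k)^K$. Let $Z$ be the norm one torus of $E/F$. For an admissible place $w$, let $\Delta$ be the maximal $p$-quotient of the finite group
\[
Z(F)\backslash Z(\A_F^\infty)/\det K(w),
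\]
and let $c\in\Delta$ be the image of $d\in Z(F_v)$.

We claim that $c$ has order at most $b$. Write $[\det]$ for the natural function from $H(F)\backslash H(\A_F^\infty)$ to $k[\Delta]$. With $y_w$ as in Proposition \ref{pr:lift}, put
\[
\Theta\coloneqq\Tr_{K(w)}^K\bigl(y_w\cdot[\det]\bigr)\in\cS_H(k)^K\otimes k[\Delta].
\]
Since $xy_w=y_w$, we have $x\Theta=[c]\Theta$. Thus the coefficients of $\Theta$ span an $x$-stable subspace of $\cS_H(k)^K$. If $f$ is the characteristic polynomial of $x$ on this subspace, then $f([c])\Theta=0$. The image of $\Theta$ under the augmentation is $\Tr_{K(w)}^Ky_w\neq0$, so some value of $\Theta$ is a unit of the local ring $k[\Delta]$. Hence $f([c])=0$. As $\deg f\leq b$, the claim follows.

We now choose $w$ so that $c$ has large order. There is an integer $m>0$ such that $d^m\in\alpha\cdot\det K$ for some $\alpha\in Z(F)\subseteq E^\times$. The element $\alpha$ is a unit away from $v$, and is not a unit at the places above $v$. The class of $d^m$ in the finite group above is that of $\alpha^{-1}\in(O_w/\fp_w)^\times$. The kernel of the map from $(O_w/\fp_w)^\times$ to that group is the image of the finite group $Z(F)\cap\det K$. It therefore suffices to find, for every $N\geq1$, an admissible place $w$ at which the order of $\alpha$ is divisible by $p^N$.

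Let $L/E$ be the extension cut out by $\rb_\fm\oplus\rb_\fn$. If $X^{p^a}-\alpha$ has abelian Galois group over $L$, then $\alpha^{|\mu(L)|}$ is a $p^a$-th power in $L$ \cite[Theorem~2]{Sch77}. This fails for large $a$, because $\alpha$ is not a unit. Fix such an $a$. There is then an element $g\in\Gal_{L(\mu_{p^\infty})}$ that fixes no $p^a$-th root of $\alpha$. The element $z$ of Lemma \ref{le:restrict}(3) acts trivially on these roots and on $\mu_{p^\infty}$. Choose a split place $w\notin\Sigma$ with Frobenius $zg$ in $L(\mu_{p^{N+a}},\alpha^{1/p^a})$. Then $\rb_\fm(\Frob_w)=1$, while $\rb_\fn(\Frob_w)$ is a scalar different from $1$. So $w$ is admissible. Moreover $q_w\equiv1\pmod{p^{N+a}}$, and $\alpha$ is not a $p^a$-th power modulo $\fp_w$. The order of $\alpha$ is therefore divisible by $p^N$, and the theorem follows.
\end{proof}

\section{Taylor--Wiles deformations}\label{ss:tw}

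Twisting moves the Hecke eigenvalues at $v$ in one direction only. To move them in all directions, we use deformations of $\rb_\fn$.

\begin{hypothesis}\label{hy:fl}
We have $p\geq2n$; every $p$-adic place of $F$ splits in $E$; and $F_v/\Q_p$ is unramified.
\end{hypothesis}

We assume Hypothesis \ref{hy:fl} in this section. It implies that $p\nmid 2r$ and $\zeta_p\notin E$. Denote by $\cH=\Z[T_{v,1},\dots,T_{v,r},T_{v,r}^{-1}]$ the spherical Hecke algebra of $H(F_v)$.

Take the data of Lemma \ref{le:restrict} for a generic eigenform $\varphi$ fixed by $K_v=\GL_r(O_v)$. Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\lambda$ and residue field $\F\subseteq k$, so that all these data are defined over $\F$. The forms $y_Q$ constructed above are then defined over $\F$. We extend $\rb_\fn$ to a homomorphism $\overline\varrho\colon\Gal_F\to\cG_r(\F)$, where $\cG_r$ is the group of \cite[\S2.1]{CHT08}, and write $\ad$ for $M_r(\F)$ with the adjoint action of $\Gal_F$. Put
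\[
h\coloneqq\max\{1,\dim\mathrm{H}^1(\Gal_{F,\Sigma},\ad(1))\}.
\]

\begin{lemma}\label{le:primes}
For every $N\geq1$, there is a set $Q$ of $h$ admissible places such that
\begin{enumerate}
\item for $w\in Q$, we have $q_w\equiv1\pmod{p^N}$, and $\rb_\fn(\Frob_w)$ has distinct eigenvalues;
\item the map $\mathrm{H}^1(\Gal_{F,\Sigma},\ad(1))\to\bigoplus_{w\in Q}\mathrm{H}^1(F_w,\ad(1))$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma\coloneqq\rb_\fn(\Gal_{E(\zeta_p)})$ contains $\rb_\fn(I_u)$, so it is absolutely irreducible. As $p\geq2(r+1)$, we have $\mathrm{H}^1(\Gamma,\F)=\mathrm{H}^1(\Gamma,\ad)=0$ by \cite{GHTT12}. Let $L$ be the compositum of $E(\zeta_{p^N})$ and the field cut out by $\rb_\fn$. Since $\Gamma$ has no quotient of order $p$, we have $\Gal(L/E(\zeta_p))=\Gamma\times C$, where $C=\Gal(E(\zeta_{p^N})/E(\zeta_p))$. Therefore
\[
\mathrm{H}^1(\Gamma\times C,\ad(1))=\Hom(C,\F(1)).
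\]
The group $\Gal(E(\zeta_p)/E)$ acts on this space by a nontrivial character, so $\mathrm{H}^1(\Gal(L/E),\ad(1))=0$. As $p$ is odd, a cocycle $\psi$ representing a nonzero class in $\mathrm{H}^1(\Gal_{F,\Sigma},\ad(1))$ restricts to a nonzero homomorphism on $\Gal_L$.

If $g\in I_u$ and $\rb_\fn(g)$ has distinct eigenvalues, then $(g-1)\ad(1)$ is the orthogonal complement of $\F[\rb_\fn(g)]$ for the trace form. By Lemma \ref{le:restrict}(4), we can choose such a $g$ with $\psi(\Gal_L)\not\subseteq(g-1)\ad(1)$. There is then $g'\in\Gal_L\cdot g$ with $\psi(g')\notin(g'-1)\ad(1)$.

The element $z$ acts trivially on $\ad(1)$, on $\mu_{p^N}$ and in $\rb_\fm$. It generates a pro-$\ell$ group, so $\psi(z)=0$. Hence $g'z^j$ has the properties of $g'$ just stated, for every $j$. The scalar $\rb_\fn(z)$ has order at least $\ell>nr$. So for some $j$, the matrices $\rb_\fm(g'z^j)$ and $\rb_\fn(g'z^j)$ have no common eigenvalue. The Chebotarev density theorem now gives infinitely many admissible places that satisfy (1) and at which $\psi$ is nonzero. Without $\psi$, the same argument gives infinitely many admissible places satisfying (1). The lemma follows by choosing the places one at a time.
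\end{proof}

Let $R_v$ be the ring classifying the Fontaine--Laffaille lifts of $\rb_\fn|_{\Gal_{F_v}}$ with weights $0,\dots,r-1$. It is a power series ring over $\cO$ in $r^2+f\,r(r-1)/2$ variables, where $f\coloneqq[F_v:\Q_p]$ \cite[\S2.4.1]{CHT08}.

\begin{lemma}\label{le:fl}
There are elements $\tau_1,\dots,\tau_r\in R_v$ such that, at every $\overline\Q_p$-point, the $f$-th power of the crystalline Frobenius has characteristic polynomial $\sum_i(-1)^iq_v^{i(i-1)/2}\tau_iX^{r-i}$, with $\tau_0=1$. Their images in $R_v/\lambda$ are algebraically independent over $\F$.
\end{lemma}

\begin{proof}
The Fontaine--Laffaille module of a lift is a sum $\bigoplus_{j\in\Z/f}M_j$ of filtered free modules of rank $r$, whose graded pieces in degrees $0,\dots,r-1$ are free of rank one. In bases adapted to the filtrations, the Frobenius $M_j\to M_{j+1}$ has matrix
\[
A_j\cdot\diag(1,p,\dots,p^{r-1}).
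\]
Here the invertible matrices $A_j$ describe the divided Frobenii, and they may be any lifts of the residual matrices $\overline A_j$. The ring $\widetilde R$ classifying lifts together with adapted bases (lifting fixed residual ones) is therefore formally smooth both over $R_v$ and over the power series ring $\cO[[A_j-\overline A_j]]$ in the matrix entries.

The $i$-th exterior power of $\diag(1,p,\dots,p^{r-1})$ is $p^{i(i-1)/2}$ times a matrix congruent modulo $p$ to the projector onto the first basis vector. So the trace of the $f$-th power of Frobenius on the $i$-th exterior power has the form $q_v^{i(i-1)/2}\tau_i$ with $\tau_i\in R_v$. In $\widetilde R$ we have
\[
\tau_i\equiv\prod_{j\in\Z/f}m_i(A_j)\pmod p,
\]
where $m_i$ is the leading principal minor of size $i$. These $r$ polynomials are algebraically independent, as one sees on diagonal matrices. Since the map $\F[[A_j-\overline A_j]]\to\widetilde R/\lambda$ is injective, the lemma follows.
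\end{proof}

\begin{theorem}\label{th:free}
Assume Hypothesis \ref{hy:fl}. Let $\varphi$ be a generic eigenform fixed by $\GL_r(O_v)\subseteq H(F_v)$. Then $D\varphi\neq0$ for every nonzero $D\in\cH\otimes k$.
\end{theorem}

\begin{proof}
Suppose that $D\varphi=0$. We may assume that $D\in\F[T_{v,1},\dots,T_{v,r}]$. Take $N\geq1$ and a set $Q$ as in Lemma \ref{le:primes}, and put $d\coloneqq rh$. All constants below are independent of $N$.

\emph{The automorphic side.} Let $K_0(Q)\subseteq K$ be the subgroup with Iwahori level at the places in $Q$. Let $\Delta$ be the maximal $p$-quotient of $\prod_{w\in Q}((O_w/\fp_w)^\times)^r$. It is a product of $d$ cyclic groups of order at least $p^N$. Let $K_1(Q)$ be the kernel of the natural map $K_0(Q)\to\Delta$. Put $S\coloneqq\cS_H(\cO)^{K_1(Q)}_\fn$, and let $\T$ be the image of $\T_H^{\Sigma\cup Q}\otimes\cO$ in the endomorphism ring of $S$. It is a reduced local ring, flat over $\cO$. Since $\rb_\fn$ is absolutely irreducible, the $\rho_\sigma$ glue to a lift $\varrho\colon\Gal_{F,\Sigma\cup Q}\to\cG_r(\T)$ of $\overline\varrho$, with a multiplier independent of $Q$, as in \cite[Proposition~3.4.4]{CHT08}.

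Let $\sigma$ contribute to $S$, and let $w\in Q$. By Lemma \ref{le:primes}(1), the restriction of $\rho_\sigma$ to $\Gal_{F_w}$ is a sum of $r$ characters with distinct unramified reductions. As $q_w\equiv1\pmod p$, no two of them have cyclotomic ratio. By (G1), $\sigma_w$ is the corresponding irreducible principal series. This has two consequences.
\begin{itemize}
\item The rank $b$ of $\cS_H(\cO)^{K_0(Q)}_\fn$ is $(r!)^h$ times that of $\cS_H(\cO)^K_\fn$. Since $K_u$ is pro-$\ell$, the group $\Delta$ acts freely on $H(F)\backslash H(\A_F^\infty)/K_1(Q)$. So $S$ is free over $\cO[\Delta]$ of the constant rank $b$.
\item Each of the $d$ standard generators of $\Delta$, acting on $S$, is a root of the characteristic polynomial of $\varrho(\gamma)$ for some $w\in Q$ and $\gamma\in I_w$. So the ring generated by $\T$ and $\Delta$ is a $\T$-module with $r^d$ generators.
\end{itemize}
By (G2), the operator $T_{v,i}$ acts on $S$ as the image of $\tau_i$ under the map $R_v\to\T$ given by $\varrho$. We may therefore put $A\coloneqq\T/(\lambda,D)$. Denote its maximal ideal by $\fn_A$.

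Let $M$ be the $\F$-dual of the kernel of $D$ on $S/\lambda$. It is a module over $A[\Delta]$, generated by $b$ elements over $\F[\Delta]$. By Proposition \ref{pr:lift}, the form $\Tr_{K(Q)}^{K_1(Q)}y_Q$ lies in this kernel, and it is not killed by $\sum_{g\in\Delta}g$. This sum spans the socle of $\F[\Delta]$, so the form generates a free $\F[\Delta]$-module. Hence $M$ surjects onto $\F[\Delta]$; in particular $A\neq0$. Let $\fa$ be the augmentation ideal of $\F[\Delta]$. Since $\dim M/\fa M\leq b$, we have $\fn_A^bM\subseteq\fa M$. It follows that for $1\leq j\leq p^N$,
\begin{equation}\label{eq:lower}
\binom{j+d-1}{d}\leq\dim M/\fa^jM\leq b\,r^d\dim A/\fn_A^{bj}.
\end{equation}

\emph{The Galois side.} Consider the deformations of $\overline\varrho$ with the fixed multiplier that are unramified outside $\Sigma\cup Q$ and framed at the places of $\Sigma$. We have $\mathrm{H}^0(F,\ad)=0$, since complex conjugation acts on the scalars by $-1$. We have $\mathrm{H}^0(F,\ad(1))=0$, since $\zeta_p\notin E$. The universal ring thus surjects onto $\T[[Y_1,\dots,Y_t]]$, where $t\coloneqq r^2|\Sigma|$. Over the completed tensor product of the local lifting rings at the places of $\Sigma$, it is generated by
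\[
g=\dim\ker\Bigl(\mathrm{H}^1(\Gal_{F,\Sigma\cup Q},\ad)\to\bigoplus_{w\in\Sigma}\mathrm{H}^1(F_w,\ad)\Bigr)+\sum_{w\in\Sigma}\dim\mathrm{H}^0(F_w,\ad)
\]
elements, by the usual computation of the tangent space \cite[\S3.2]{Kis09}. The Selmer group dual to this kernel vanishes by Lemma \ref{le:primes}(2). The Greenberg--Wiles formula gives
\[
g=\sum_{w\in Q}\dim\mathrm{H}^0(F_w,\ad(1))-\sum_{w\mid\infty}\dim\mathrm{H}^0(F_w,\ad)\leq g_0\coloneqq d-[F:\Q]\frac{r(r-1)}{2}.
\]
Here we used that the invariants at a real place form an orthogonal or a symplectic Lie algebra.

For $w\in\Sigma$, the map from the local lifting ring to $\T[[Y_1,\dots,Y_t]]$ factors through an $\cO$-flat quotient $R_w$ independent of $Q$, as follows.
\begin{itemize}
\item For $w\nmid p$, we take the maximal $\cO$-flat quotient. It has relative dimension $r^2$, whether or not $w$ is split \cite[Theorem~A]{BG19}.
\item For $w\mid p$ with $w\neq v$, the representations of $H(F_w)$ with a $K_w$-fixed vector have finitely many inertial types. By (G2), we may take the reduced $\cO$-flat quotient for the potentially semistable lifts of these types with weights $0,\dots,r-1$. It has relative dimension $r^2+[F_w:\Q_p]\,r(r-1)/2$ \cite[Theorem~3.3.4]{Kis08}.
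\item For $w=v$, we take the ring $R_v$ above. By Lemma \ref{le:fl}, $D(\tau_1,\dots,\tau_r)$ is a nonzero element of the domain $R_v/\lambda$.
\end{itemize}
Therefore $A[[Y_1,\dots,Y_t]]$ is a quotient of the ring
\[
\Bigl(\widehat{\bigotimes}_{w\in\Sigma}R_w\Bigr)[[X_1,\dots,X_{g_0}]]\Big/\bigl(\lambda,D(\tau_1,\dots,\tau_r)\bigr),
\]
which is independent of $N$ and has dimension at most $t+d-1$. Comparing Hilbert--Samuel functions, we find a constant $C$ such that for all $m\geq1$,
\[
\binom{m+t-1}{t}\dim A/\fn_A^m\leq\dim A[[Y]]/(\fn_A,Y)^{2m}\leq Cm^{t+d-1}.
\]
Thus $\dim A/\fn_A^m\leq t!\,Cm^{d-1}$. By \eqref{eq:lower}, there is a constant $C'$ with $j^d\leq C'j^{d-1}$ for all $j\leq p^N$. This is absurd for large $N$, and the theorem is proved.
\end{proof}

\section{Degenerate representations}

We identify $G(F_v)$ with $\GL_n(F_v)$, and omit $v$ from $O,\fp,\varpi,q$. The stabilizer of a nonzero vector and a complementary hyperplane is conjugate to $H(F_v)$. So Theorems \ref{th:twist} and \ref{th:free} apply to every such stabilizer.

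\begin{theorem}\label{th:end}
Let $\fm$ be generic. Take $2\leq j\leq n$, a smooth character $\eta\colon F_v^\times\to k^\times$, and a smooth $k$-representation $\tau$ of $\GL_{n-j}(F_v)$. Then there is no nonzero $\GL_n(F_v)$-equivariant map from $(\eta\circ\det_j)\times\tau$ or $\tau\times(\eta\circ\det_j)$ to $\cS(K^v)_\fm$.
\end{theorem}

\begin{proof}
Consider the first representation. Let $P$ be the inducing parabolic subgroup, and $\overline N$ the opposite unipotent radical. For $\xi\in\tau$, let $f_\xi$ be the function supported on $P\overline N(O)$ with value $\xi$ on $\overline N(O)$. The translates of the $f_\xi$ under the opposite parabolic subgroup span the functions supported in the big cell. So the $f_\xi$ generate the induced representation.

Put $t\coloneqq\diag(\varpi^{-1},1,\dots,1)$. For $c\in O^{n-j}$, let $\overline n(c)\in\overline N$ be the matrix whose lower left block has first column $c$ and other columns zero. On $\overline N$, the function $tf_\xi$ is supported on those elements of $\overline N(O)$ whose lower left block has first column divisible by $\varpi$, and it takes the value $\eta(\varpi)^{-1}\xi$ there. Hence $xf_\xi=f_\xi$, where
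\[
x\coloneqq\eta(\varpi)\sum_{c\bmod\varpi}\overline n(c)\,t .
\]
The matrices $\overline n(c)t$ all have determinant $\varpi^{-1}$. Since $j\geq2$, they fix the second basis vector and preserve the span of the others. By Theorem \ref{th:twist} and Remark \ref{re:eigen}, every $f_\xi$ has image zero in $\cS(K^v)_\fm$.

For the second representation, we argue in the same way with $t=\diag(1,\dots,1,\varpi)$, the last row of the lower left block, and the $(n-1)$-st basis vector.
\end{proof}

For $c\geq1$, let $K_1(c)\subseteq\GL_a(O)$ be the subgroup of matrices whose last row is congruent to $(0,\dots,0,1)$ modulo $\fp^c$. By a \emph{newvector} in a smooth representation of $\GL_a(F_v)$ we mean a nonzero vector fixed by some $K_1(c)$. If a nonzero vector is fixed by $\GL_{a-1}(O)$, then its translate by a large power of $\diag(\varpi^{-1},\dots,\varpi^{-1},1)$ is a newvector.

\begin{lemma}\label{le:gl2}
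Suppose that $p$ is odd. Then every supersingular representation $\sigma$ of $\GL_2(F_v)$ has a newvector.
\end{lemma}

\begin{proof}
Write $u(b)$ for the upper triangular unipotent matrix with entry $b$, and $\kappa$ for $O/\fp$. Since $\sigma$ is infinite-dimensional, $u(F_v)$ acts nontrivially. So some vector is fixed by $u(\fp)$ but not by $u(O)$. The augmentation ideal of $k[u(O)/u(\fp)]$ is generated by the elements
\[
Y_\iota\coloneqq\sum_{\beta\in\kappa^\times}\iota(\beta)^{-1}u([\beta]),
\]
where $\iota$ runs over the embeddings $\kappa\to k$. Hence some $Y=Y_\iota$ is nonzero on $\sigma$. The element $Y^q$ is the conjugate of $Y$ by $\diag(q,1)$, so it is nonzero on $\sigma$ too. Choose an eigenvector $\xi$ of $\diag([\kappa^\times],1)$ with $Y^q\xi\neq0$. The operator $Y$ multiplies eigencharacters by $\iota$, so one of the nonzero vectors $Y^j\xi$ with $0\leq j<q$ is fixed by this group. The pro-$p$ group $\diag(1+\fp,1)$ acts on the space of such fixed vectors, and fixes a nonzero element of it. That element is fixed by $\GL_1(O)$.
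\end{proof}

We need one input in characteristic zero. Put $R\coloneqq W(k)$ and fix an embedding $R\to\C$. We lift $k$-valued characters to $R$ by the Teichm\"uller map. The module $\Sp_Q(R)$ is free over $R$, with reduction $\Sp_Q(k)$ \cite{GK14}. We recall the following facts about the derivatives $\Pi^{(i)}$ of a smooth complex representation $\Pi$ of $\GL_a(F_v)$ \cite[\S\S3--4]{BZ77}. They are stated up to unramified twists of the factors, which play no role here.
\begin{itemize}
\item[(D1)] The restriction of $\Pi$ to $\GL_{a-1}(F_v)$ has a filtration with graded pieces $\Pi^{(i)}\times\ind_{N_{i-1}}^{\GL_{i-1}}\psi$ for $1\leq i\leq a$.
\item[(D2)] Derivatives are exact and preserve finite length. The representation $(\Pi_1\times\Pi_2)^{(i)}$ has a filtration with graded pieces $\Pi_1^{(i_1)}\times\Pi_2^{(i_2)}$ for $i_1+i_2=i$.
\item[(D3)] The first derivative of a character $\eta\circ\det_a$ is $\eta\circ\det_{a-1}$, and its higher derivatives vanish.
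\end{itemize}

\begin{lemma}\label{le:steinberg}
Let $Q$ be a standard parabolic subgroup of $\GL_a(F_v)$, and $\eta$ a smooth $k$-valued character of $F_v^\times$.
\begin{enumerate}
\item If $Q$ is not the Borel subgroup, then $\Sp_Q(\C)^{(a)}=0$.
\item If $Q$ is the Borel subgroup or $\eta$ is unramified, then $\Sp_Q(R)\otimes(\eta\circ\det)$ has a newvector with nonzero reduction.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $Q$ has $m$ blocks, of sizes $a_1,\dots,a_m$. By (D2) and (D3), the derivatives of $\Ind_Q\C$ of order greater than $m$ vanish. This gives (1). For the same reason, the $m$-th derivative of $\Ind_{Q'}\C$ vanishes for $Q'\supsetneq Q$. Thus the $m$-th derivative of $\Sp_Q(\C)\otimes(\eta\circ\det)$ is
\[
(\eta\circ\det\nolimits_{a_1-1})\times\cdots\times(\eta\circ\det\nolimits_{a_m-1}).
\]
Under the assumption of (2), it has a spherical vector. So does $\ind_{N_{m-1}}^{\GL_{m-1}}\psi$. By (D1), the representation $\Sp_Q(\C)\otimes(\eta\circ\det)$ has a nonzero $\GL_{a-1}(O)$-fixed vector. The same then holds over $R$. Since $\Sp_Q(R)$ is free, we may divide such a vector by a power of $p$ so that its reduction is nonzero. A translate of it is the desired newvector.
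\end{proof}

\begin{proposition}\label{pr:torsion}
Let $\pi$ be a degenerate representation, written as in \eqref{eq:herzig}. Suppose that $\eta_i$ is unramified for every degenerate factor $\sigma_i$, and that every supersingular factor has a newvector. Then $\pi$ contains a nonzero $\GL_r(O)$-fixed vector that is killed by a nonzero element of $\cH\otimes k$.
\end{proposition}

\begin{proof}
For each $i$, we choose a smooth representation $\widetilde\sigma_i$ on a free $R$-module, an equivariant map $\widetilde\sigma_i\to\sigma_i$, and a newvector $\xi_i\in\widetilde\sigma_i$ with nonzero image. For a generalized Steinberg factor we use Lemma \ref{le:steinberg}(2). For a supersingular factor we take $\ind_{K_1(c)}R$ for a suitable $c$. Put $\Pi\coloneqq\widetilde\sigma_1\times\cdots\times\widetilde\sigma_s$, which is torsion free over $R$.

We first construct a newvector in $\Pi$ with nonzero image in $\pi$. By induction, it is enough to treat two factors, with $\xi_i$ fixed by $K_1(c_i)$. Let $P$ be the inducing parabolic subgroup, and put $c\coloneqq c_1+c_2$. Let $\epsilon_i$ be the row vector $(0,\dots,0,1)$ of the size of the $i$-th block. Choose $\gamma\in\GL_n(O)$ such that $\gamma^{-1}$ has last row $\epsilon\coloneqq(\varpi^{c_2}\epsilon_1,\epsilon_2)$. An element $\left(\begin{smallmatrix}g_1&*\\0&g_2\end{smallmatrix}\right)$ of $P\cap\gamma K_1(c)\gamma^{-1}$ is integral and fixes $\epsilon$ modulo $\fp^c$. This forces $g_1\in K_1(c_1)$ and $g_2\in K_1(c_2)$. So there is a $K_1(c)$-fixed function $\xi$, supported on $P\gamma K_1(c)$, with $\xi(\gamma)=\xi_1\otimes\xi_2$. Its image is nonzero. Note that $K_1(c)$ contains $\GL_r(O)$.

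Next, fix a degenerate factor $\sigma_i$. By Lemma \ref{le:steinberg}(1), every nonzero derivative of $\widetilde\sigma_i\otimes\C$ is a representation of finite length of some $\GL_b(F_v)$ with $b\geq1$. By (D1) and (D2), the restriction of $\Pi\otimes\C$ to $\GL_r(F_v)$ therefore has a finite filtration with graded pieces of the form $\Pi'\times\rho\times\Pi''$. Here $\rho$ is an irreducible representation of some $\GL_b(F_v)$ with $b\geq1$, and $\Pi',\Pi''$ are smooth.

If $\rho$ is ramified, such a piece has no spherical vector. Otherwise, the Satake transform to the Levi subgroup shows that, on its spherical vectors, the Hecke polynomial \eqref{eq:hecke} is divisible by a monic polynomial of degree $b$ with scalar coefficients. These vectors are then killed by the value of \eqref{eq:hecke} at some $\alpha\in\C$, which is a nonzero element of $\cH\otimes\C$. Taking the product over the graded pieces, we find that $\xi$ is killed by a nonzero element of the domain $\cH\otimes\C$.

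Since $\C$ is flat over $R$, the annihilator of $\xi$ in $\cH\otimes R$ is nonzero. Since $\Pi$ is torsion free, this annihilator contains an element that is not divisible by $p$. The reduction of that element kills the image of $\xi$ in $\pi$.
\end{proof}

\begin{theorem}\label{th:middle}
Assume Hypothesis \ref{hy:fl}, and let $\fm$ be generic. Let $\pi$ be a degenerate representation, written as in \eqref{eq:herzig}. Suppose that
\begin{enumerate}
\item the characters $\eta_i$ of the degenerate factors all have the same restriction to $O^\times$;
\item every twist of a supersingular factor has a newvector (which is automatic for $\GL_2$).
\end{enumerate}
Then $\pi$ does not embed in $\cS(K^v)_\fm$.
\end{theorem}

\begin{proof}
The claim in parentheses is Lemma \ref{le:gl2}. Suppose that $\pi$ embeds. Let $Z$ be the norm one torus of $E/F$. The group $O^\times\subseteq Z(F_v)$ injects into the profinite group $Z(F)\backslash Z(\A_F^\infty)$, so the character of $O^\times$ in (1) extends to a smooth $k$-valued character $\chi$ of that group. We multiply all forms by $\chi^{-1}\circ\det$ and shrink $K^v$. By Remark \ref{re:generic}(1), we may thus assume that the characters in (1) are unramified. Proposition \ref{pr:torsion} and Remark \ref{re:eigen} now give a generic eigenform that is fixed by $\GL_r(O)$ and killed by a nonzero element of $\cH\otimes k$. This contradicts Theorem \ref{th:free}.
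\end{proof}

\begin{corollary}\label{co:main}
Let $\fm$ be generic, and let $\pi$ be an irreducible subrepresentation of $\cS(K^v)_\fm$. Then $\pi$ is not degenerate in each of the following cases:
\begin{enumerate}
\item $n=3$;
\item $n\leq5$ and Hypothesis \ref{hy:fl} holds;
\item $\pi$ is a twist of a constituent of an unramified principal series, and Hypothesis \ref{hy:fl} holds.
\end{enumerate}
In particular, Conjecture \ref{co:ihara} holds in cases (1) and (2).
\end{corollary}

\begin{proof}
The supersingular factors of $\pi$ and the blocks of the $Q_i$ partition $\{1,\dots,n\}$ into intervals. Call an interval \emph{long} if it comes from a block of some $Q_i$ of size at least two. Then $\pi$ is degenerate if and only if there is a long interval. If a long interval contained $1$ or $n$, then $\pi$ would be a quotient of one of the representations in Theorem \ref{th:end}, which is impossible. This proves (1).

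For $n\leq5$, it follows that there is at most one long interval. If there is one, then the supersingular factors have size two, and Theorem \ref{th:middle} gives a contradiction. This proves (2).

In case (3), there are no supersingular factors, and all the $\eta_i$ agree on $O^\times$ \cite[\S8]{Her11}. So Theorem \ref{th:middle} applies again.
\end{proof}

\begin{corollary}
Let $\fm$ be generic, and let $\Pi$ be a principal series representation of $\GL_n(F_v)$ over $k$. Suppose that we are in case (1) or (2) of Corollary \ref{co:main}, or that $\Pi$ is unramified and Hypothesis \ref{hy:fl} holds. Then every nonzero equivariant map $\Pi\to\cS(K^v)_\fm$ has irreducible image.
\end{corollary}

\begin{proof}
By \cite[\S\S7--8]{Her11}, the representation $\Pi$ is multiplicity free of finite length. It has a unique irreducible quotient $\pi$, which is its only constituent that is not degenerate. By Corollary \ref{co:main}, the socle of the image is $\pi$. Since $\pi$ occurs only once, the socle is not contained in the unique maximal subrepresentation of the image. Hence the image equals its socle.
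\end{proof}

\begin{remark}\label{re:left}
Our results leave Conjecture \ref{co:ihara} open only for representations in which no long interval contains $1$ or $n$, and then only in the following situations:
\begin{itemize}
\item $n\geq4$ and Hypothesis \ref{hy:fl} fails;
\item $n\geq6$ and two degenerate factors have characters that differ on $O^\times$;
\item $n\geq6$ and some twist of a supersingular factor of size at least three has no newvector.
\end{itemize}
In the last two cases one would have to restrict to forms on $H$ of other Serre weights, for which we have no analogue of Lemma \ref{le:fl} in general.
\end{remark}

\end{document}
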